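\documentclass[oneside,a4paper,12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath,mathtools,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vfi}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\oB}{\overline{B}}
\newcommand{\tw}{\widetilde{w}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Asymptotic self--similarity of blowing--up waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $u$ solves $\pa_t^2u=\Delta u+u^p$ in $\R^N$ and blows up along the graph of a function $T$, we look at its rescalings
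\[
y\mapsto (T(x_0)-t)^{\frac2{p-1}}\,u\bigl(t,x_0+(T(x_0)-t)y\bigr)
\]
at a non--characteristic point $x_0$. For the cubic equation in $\R^3$, and for the cubic and quintic equations in $\R^2$, we prove that they converge, as $t\to T(x_0)$, to a single nonzero smooth self--similar profile. No smallness, symmetry or sign condition is imposed on $u$. The argument combines a \L ojasiewicz--Simon gradient inequality with a unique continuation theorem from the light cone.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N\ge2$ and $1<p\le p_c\coloneqq1+\frac4{N-1}$, where $p_c$ is the conformal exponent. We deal with real solutions of the focusing wave equation
\begin{equation}\label{eq:NLW}
\pa_t^2u=\Delta u+|u|^{p-1}u,\qquad x\in\R^N,
\end{equation}
whose Cauchy data at $t=0$ are uniformly locally in $H^1\times L^2$. A solution which is not global has a maximal domain $\{0\le t<T(x)\}$, where $T$ is $1$--Lipschitz. A point $x_0$ is \emph{non--characteristic} if, for some $\delta\in(0,1)$, we have $T(x)\ge T(x_0)-\delta|x-x_0|$ for every $x$. For instance, every point where the blow--up occurs first is non--characteristic.

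Setting $\beta\coloneqq\frac2{p-1}$, the solution is described near $(T(x_0),x_0)$ by the function
\begin{equation}\label{eq:Similarity}
w(s,y)\coloneqq(T(x_0)-t)^\beta u(t,x),\qquad y=\frac{x-x_0}{T(x_0)-t},\qquad s=-\log(T(x_0)-t).
\end{equation}
Here $y$ ranges in the unit ball $B\subseteq\R^N$, which corresponds to the backward light cone. With $\Lambda\coloneqq y\cdot\nabla$ and $\cL\coloneqq\Delta-y_iy_j\pa^2_{ij}-2(\beta+1)\Lambda$, equation~\eqref{eq:NLW} becomes
\begin{equation}\label{eq:W}
\pa_s^2w+2\Lambda\pa_sw+(2\beta+1)\pa_sw=\cL w-\beta(\beta+1)w+|w|^{p-1}w.
\end{equation}
The stationary solutions of~\eqref{eq:W} are called \emph{profiles}, and they correspond to the self--similar solutions of~\eqref{eq:NLW}. The simplest ones come from the space independent blow--up and its Lorentz transforms:
\begin{equation}\label{eq:Solitons}
\kappa_b(y)=\bigl(\beta(\beta+1)\bigr)^{\frac1{p-1}}\frac{(1-|b|^2)^{\beta/2}}{(1+b\cdot y)^\beta},\qquad b\in B.
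\end{equation}

Starting from a Lyapunov functional found in~\cite{AM01}, Merle and Zaag~\cite{MZ03,MZ05a,MZ05b} showed that at a non--characteristic point $(w,\pa_sw)$ stays bounded, and bounded away from zero, in $H^1(B)\times L^2(B)$ (see Theorem~\ref{thm:MZ}). The blow--up thus occurs at the self--similar rate, and the next question is whether $w$ converges to a profile. In one space dimension they proved that it does~\cite{MZ07}, using the fact that the only nonzero profiles are $\pm\kappa_b$.

In higher dimension there are other profiles, infinitely many already among the radial ones for $N=p=3$~\cite{BBMW10}. They are not classified, and they are not known to be nondegenerate. As far as we know, convergence has been obtained only in situations where the limit belongs to the family $\pm\kappa_b$: for data satisfying certain positivity conditions~\cite{CF86}, for radial solutions away from the origin~\cite{MZ11}, and for solutions which come close to that family~\cite{DS12,MZ16,Os24}. For a general solution and $p<p_c$, the Lyapunov functional dissipates in the whole ball. This gives \emph{sub--convergence}, that is, convergence to profiles along sequences of times, but different sequences could have different limits. For $p=p_c$ the dissipation is concentrated on $\pa B$, and we are not aware of a proof even of sub--convergence.

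We answer the question whenever the nonlinearity is analytic, that is, whenever $p\le p_c$ is an odd integer. This includes the cubic wave equation in $\R^3$, which is conformal.

\begin{thm}\label{thm:Main}
Let $(N,p)$ be one of the pairs $(3,3)$, $(2,3)$, $(2,5)$. Let $u$ be a non--global solution of~\eqref{eq:NLW}, let $x_0$ be a non--characteristic point and let $w$ be given by~\eqref{eq:Similarity}. Then there exist a nonzero profile $\vfi\in C^\infty(\oB)$ and constants $C,\gamma>0$ such that
\[
\|w(s)-\vfi\|_{H^1(B)}+\|\pa_sw(s)\|_{L^2(B)}\le Cs^{-\gamma}
\]
for all large $s$. If the Cauchy data are smooth, then $w(s)\to\vfi$ in $C^k(\oB)$ for every $k$.
\end{thm}

The limit is unique as a function of $y$, not merely up to rotations and Lorentz transformations. In two cases it can be identified.

\begin{cor}\label{cor:Soliton}
In the setting of Theorem~\ref{thm:Main}, assume that $u$ is bounded below in the backward light cone of $(T(x_0),x_0)$, or that at some time the Lyapunov functional~\eqref{eq:Energy} is less than twice its value at $\kappa_0$. Then $\vfi=\pm\kappa_b$ for some $b\in B$.
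\end{cor}

We point out that some assumption on $x_0$ is needed, since already in dimension one $w$ splits into several solitons at characteristic points~\cite{MZ12}. We do not treat the other exponents $p\le p_c$, for which the energy is not analytic near sign--changing profiles.

Our main tool is a \emph{\L ojasiewicz--Simon gradient inequality}~\cite{Lo63,Si83,Ch03,FM20}. We use it following the scheme of Mantegazza and Pozzetta~\cite{MP22}, who upgraded the sub--convergence of higher order flows of hypersurfaces to full convergence. One shows that the second variation at a limit point is Fredholm, deduces the inequality, and then proves that the solution cannot leave the neighborhood where the inequality holds. For wave equations with damping in the interior this method goes back to Haraux and Jendoubi~\cite{HJ99}, and a dissipative boundary condition was treated in~\cite{WZ06}. For parabolic blow--up it is the standard way to prove uniqueness of tangent flows, see~\cite{Sc14,CM15,CS21} and the recent~\cite{LYZ26}.

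The scheme requires the dissipation to control the speed of the solution. When $p=p_c$ this is the main difficulty, since the dissipation only sees $\pa_sw$ on $\pa B$, which is a characteristic surface and carries no boundary condition. We recover such a control, averaged in time, in Lemma~\ref{lem:Observability}. Its proof is a compactness--uniqueness argument of the kind used in control theory (see~\cite{DLZ03,JL13}). The uniqueness part is Proposition~\ref{prop:UC}, which we prove by a Carleman estimate on hyperbolic space. Related unique continuation theorems from infinity are in~\cite{Ma91,AS15}.

\subsection*{Notation and similarity variables}
From now on $(N,p)$ is one of the three pairs of Theorem~\ref{thm:Main}. We set
\[
\alpha\coloneqq\beta-\frac{N-1}2,\qquad\rho(y)\coloneqq(1-|y|^2)^\alpha,
\]
so that $\alpha=0$ in the conformal cases $(3,3)$ and $(2,5)$, while $\alpha=1/2$ in the case $(2,3)$. We write $\cH^k\coloneqq H^k(B)\times H^{k-1}(B)$ for $k\ge1$, and $\cH\coloneqq\cH^1$. Since $H^1(B)\hookrightarrow L^{2p}(B)$, the map $f\mapsto f^p$ from $H^1(B)$ to $L^2(B)$ is Lipschitz on bounded sets.

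Given $(f,g)\in\cH^k$, extend it to $\R^N$ and let $v$ be the free wave with Cauchy data $(f,g)$ at time zero. For $\sigma\ge0$ and $\ell=e^{-\sigma}$ we define
\begin{equation}\label{eq:Semigroup}
S(\sigma)(f,g)(y)\coloneqq\bigl(\ell^\beta v(1-\ell,\ell y),\ \ell^{\beta+1}\pa_tv(1-\ell,\ell y)\bigr),\qquad y\in B.
\end{equation}
By finite speed of propagation the extension plays no role, and $S$ is a strongly continuous semigroup on each $\cH^k$. If $I$ is an interval and $F\in C(I;L^2(B))$, a \emph{solution with source $F$} is a curve $W=(w,\tw)\in C(I;\cH)$ such that
\begin{equation}\label{eq:Duhamel}
W(s)=S(s-s')W(s')+\int_{s'}^sS(s-\sigma)(0,F(\sigma))\,d\sigma\qquad\text{for $s'\le s$ in $I$.}
\end{equation}
This is Duhamel's formula, written in the variables~\eqref{eq:Similarity}, for the system
\begin{equation}\label{eq:System}
\pa_sw=\tw-\Lambda w-\beta w,\qquad\pa_s\tw=\Delta w-\Lambda\tw-(\beta+1)\tw+F,
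\end{equation}
which is equivalent to~\eqref{eq:W} with $F$ in place of $|w|^{p-1}w$. In particular $w\in C^1(I;L^2(B))$. We simply say \emph{solution} when $F=w^p$. The function in~\eqref{eq:Similarity} gives a solution, with $\tw=(T(x_0)-t)^{\beta+1}\pa_tu$.

We have $\cL f=\rho^{-1}\operatorname{div}\bigl(\rho(\nabla f-y\Lambda f)\bigr)$, and $\nabla f-y\Lambda f$ is tangent to $\pa B$. Hence, for $f,g\in C^\infty(\oB)$,
\begin{equation}\label{eq:Q}
\begin{split}
Q(f,g)&\coloneqq\int_B\bigl(\nabla f\cdot\nabla g-\Lambda f\,\Lambda g+\beta(\beta+1)fg\bigr)\rho\,dy\\
&\phantom{:}=\int_B\bigl(\beta(\beta+1)f-\cL f\bigr)g\,\rho\,dy.
\end{split}
\end{equation}
Let $X$ be the completion of $C^\infty(\oB)$ with respect to the scalar product $Q$. Clearly $H^1(B)\hookrightarrow X$.

The space $X$ has a simple geometric description. Let $n\coloneqq2\beta+2\in\{3,4\}$ and let $\pi:\SSS^n\to\oB$ be the projection on the first $N$ coordinates. The image of the volume measure under $\pi$ is a multiple of $\rho\,dy$. Moreover $\Delta_{\SSS^n}(f\circ\pi)=(\cL f)\circ\pi$, and
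\begin{equation}\label{eq:Yamabe}
\beta(\beta+1)=\frac{n(n-2)}4,\qquad p+1=\frac{2n}{n-2}.
\end{equation}
Thus $f\mapsto f\circ\pi$ identifies $X$ with a closed subspace of $H^1(\SSS^n)$. It follows that $X\hookrightarrow L^{p+1}(\rho\,dy)$, and that the embedding $X\hookrightarrow L^2(\rho\,dy)$ is compact. Under this identification the profiles are solutions, of any sign, of the Yamabe equation on $\SSS^n$.

Finally, for $f\in X$ and $W=(w,\tw)\in\cH$ we define
\begin{equation}\label{eq:Energy}
\begin{split}
J(f)&\coloneqq\frac12Q(f,f)-\frac1{p+1}\int_Bf^{p+1}\rho\,dy,\\
\cE(W)&\coloneqq J(w)+\frac12\int_B(\tw-\Lambda w-\beta w)^2\rho\,dy.
\end{split}
\end{equation}
The dissipation will be measured by
\[
\|f\|_*^2\coloneqq\int_{\pa B}f^2\quad\text{if }\alpha=0,\qquad\quad\|f\|_*^2\coloneqq2\alpha\int_B\frac{f^2\rho}{1-|y|^2}\,dy\quad\text{if }\alpha=\tfrac12.
\]
In both cases $\|\cdot\|_*$ is a continuous seminorm on $H^1(B)$.

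\section{Preliminary computations}

We start with two estimates for the free evolution. The first is of a well--known type (see~\cite{DS12,Os24}), and the second is in the spirit of J\"orgens' argument~\cite{Jo61}.

\begin{lemma}\label{lem:Free}
For every $k\ge1$ and $\sigma\ge0$ we have
\begin{equation}\label{eq:Decay}
\|S(\sigma)\|_{\cH^k\to\cH^k}\le C_ke^{-\sigma/4}.
\end{equation}
Moreover, if $f\in H^1(B)$ and $\sigma>0$, the first component of $S(\sigma)(0,f^p)$ satisfies
\begin{equation}\label{eq:Sup}
\bigl\|[S(\sigma)(0,f^p)]_1\bigr\|_{L^\infty(B)}\le C(1+\sigma^{-1/2})e^{-\sigma/2}\|f\|^p_{H^1(B)}.
\end{equation}
\end{lemma}

\begin{proof}
Take $(f,g)$ of unit norm in $\cH^k$ and use a bounded extension operator in~\eqref{eq:Semigroup}. Then $(v,\pa_tv)$ is bounded in $H^k(\R^N)\times H^{k-1}(\R^N)$ for times in $[0,1]$. Let $1\le j\le k$. By scaling, the derivatives of order $j$ of the first component in~\eqref{eq:Semigroup}, and those of order $j-1$ of the second, have $L^2(B)$ norm at most $C\ell^{\beta+j-N/2}\le C\ell^{1/2}$. The first component itself has $L^{2p}(B)$ norm at most $C\ell^{\beta-N/(2p)}\le C\ell^{1/4}$. This proves~\eqref{eq:Decay}.

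For~\eqref{eq:Sup} we may assume by density that $f\in C^\infty_c(\R^N)$. Let $v$ be the free wave with data $(0,f^p)$ and let $0<r\le1$. If $N=3$, integrating along the rays from $x$ we get
\[
\int_{\pa B_r(x)}f^4\le4\int_{\R^3}|f|^3|\nabla f|\le C\|f\|_{H^1}^4.
\]
Kirchhoff's formula and H\"older's inequality then give
\[
|v(r,x)|\le\frac1{4\pi r}\int_{\pa B_r(x)}|f|^3\le Cr^{-1/2}\|f\|_{H^1}^3.
\]
If $N=2$, the Poisson kernel $(r^2-|z|^2)^{-1/2}$ has norm $Cr^{1/3}$ in $L^{3/2}(B_r)$. Hence $|v(r,x)|\le C\|f\|^p_{L^{3p}}\le C\|f\|_{H^1}^p$. We conclude by taking $r=1-e^{-\sigma}$, since $1/r\le1+1/\sigma$ and $\beta\ge1/2$.
\end{proof}

The next lemma contains the monotonicity formula of~\cite{AM01,MZ05a}. We state it for finite differences, so that no trace of $\pa_sw$ is involved.

\begin{lemma}\label{lem:Dissipation}
Let $W$ be a solution on $[s,s+h]$, with $h>0$. Then
\begin{equation}\label{eq:Dissipation}
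\|w(s+h)-w(s)\|_*^2\le h\,\bigl[\cE(W(s))-\cE(W(s+h))\bigr].
\end{equation}
Moreover, for every $\psi\in X$,
\begin{equation}\label{eq:Weak}
\biggl[\int_B\bigl(\tw+\Lambda w+(\beta+1)w\bigr)\psi\rho\,dy\biggr]_s^{s+h}=-\int_s^{s+h}J'(w(\sigma))\psi\,d\sigma.
\end{equation}
\end{lemma}

\begin{proof}
We have $2\beta+1=N+2\alpha$ and $\Lambda\rho=-2\alpha|y|^2\rho/(1-|y|^2)$. The divergence theorem therefore gives, for $f\in C^1(\oB)$,
\[
\int_B\bigl(\Lambda(f^2)+(2\beta+1)f^2\bigr)\rho\,dy=\|f\|_*^2.
\]
Suppose first that $W$ is a smooth solution with a smooth source $F$. Multiplying the second order equation by $\rho\,\pa_sw$ and using~\eqref{eq:Q}, we obtain
\[
\frac{d}{ds}\,\frac12\Bigl(\int_B(\pa_sw)^2\rho\,dy+Q(w,w)\Bigr)=\int_BF\,\pa_sw\,\rho\,dy-\|\pa_sw\|_*^2.
\]
By the Cauchy--Schwarz inequality it follows that
\[
\frac1h\|w(s+h)-w(s)\|_*^2\le-\frac12\Bigl[\int_B(\pa_sw)^2\rho\,dy+Q(w,w)\Bigr]_s^{s+h}+\int_s^{s+h}\!\!\int_BF\,\pa_sw\,\rho\,dy\,d\sigma.
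\]
Every term here is continuous with respect to $W\in C([s,s+h];\cH)$ and $F\in C([s,s+h];L^2)$. Approximating the initial value and the source in~\eqref{eq:Duhamel}, we see that the inequality holds for every solution with a source. If $F=w^p$, the last integral is the increment of $\frac1{p+1}\int_Bw^{p+1}\rho\,dy$, because $w$ is continuous in $L^{2p}$ and $C^1$ in $L^2$. This proves~\eqref{eq:Dissipation}.

The left hand side of~\eqref{eq:W} is $\pa_s\bigl(\tw+\Lambda w+(\beta+1)w\bigr)$. So~\eqref{eq:Weak} follows in the same way, multiplying by $\rho\psi$ with $\psi\in C^\infty(\oB)$ and then using the density of such functions in $X$.
\end{proof}

We measure the speed of a solution by
\begin{equation}\label{eq:Speed}
D(s)\coloneqq\max_{0\le h\le1}\|W(s+h)-W(s)\|_\cH.
\end{equation}

\begin{lemma}\label{lem:Gradient}
If $W$ is a solution on $[s,s+1]$ with $\|W\|_\cH\le K$, then
\[
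\|\pa_sw(s)\|_{L^2(B)}+\|J'(w(s))\|_{X^\star}\le C(K)D(s).
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:System} we have $\|\pa_sw(s+h)-\pa_sw(s)\|_{L^2}\le CD(s)$ for $h\in[0,1]$. The average of $\pa_sw$ over $[s,s+1]$ is $w(s+1)-w(s)$, whose norm is at most $D(s)$. This bounds the first term.

Similarly, $J':X\to X^\star$ is Lipschitz on bounded sets, so $J'(w(s))$ differs from its average over $[s,s+1]$ by at most $C(K)D(s)$. By~\eqref{eq:Weak} with $h=1$, this average has norm at most $CD(s)$.
\end{proof}

\section{Analysis of the linearized equation}

We need two facts about the linearization. The first concerns the stationary problem.

\begin{prop}\label{prop:Fredholm}
The functional $J:X\to\R$ is analytic. For every $\vfi\in C^\infty(\oB)$, the second variation $J''(\vfi):X\to X^\star$ is a Fredholm operator of index zero.
\end{prop}

\begin{proof}
Since $p+1$ is an integer and $X\hookrightarrow L^{p+1}(\rho\,dy)$, the functional $J$ is a continuous polynomial. We have
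\[
J''(\vfi)(f,g)=Q(f,g)-p\int_B\vfi^{p-1}fg\,\rho\,dy.
\]
The first term is the Riesz isomorphism of $X$. The second is compact, because $\vfi$ is bounded and $X$ embeds compactly in $L^2(\rho\,dy)$.
\end{proof}

The second fact concerns the evolution problem. We denote by $C_b^\infty$ the space of smooth functions on $\R\times\oB$ which are bounded together with each of their derivatives.

\begin{prop}\label{prop:UC}
Let $V,\xi\in C^\infty_b$ satisfy
\begin{equation}\label{eq:Linear}
\pa_s^2\xi+2\Lambda\pa_s\xi+(2\beta+1)\pa_s\xi=\cL\xi-\beta(\beta+1)\xi+V\xi\qquad\text{in }\R\times B.
\end{equation}
If $\|\xi(s)\|_*=0$ for every $s\in\R$, then $\xi\equiv0$.
\end{prop}

For the proof we need a Carleman estimate on the hyperbolic space $\HH^N$. Let $\varrho$ be the distance from a fixed point of $\HH^N$ and set
\[
\eta\coloneqq\log\cosh\varrho,\qquad m\coloneqq(\cosh\varrho)^{-2},\qquad P\coloneqq\pa_\tau^2-\Delta_{\HH^N}-\beta^2.
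\]
We call $\psi\in C^\infty(\R\times\HH^N)$ \emph{rapidly decreasing} if $\psi$ and its derivatives up to order two are $O(m^k)$ for every $k$, uniformly in $\tau\in\R$.

\begin{lemma}\label{lem:Carleman}
If $\psi$ is rapidly decreasing and vanishes for large $|\tau|$, then for every $\lambda\ge2$
\[
\lambda^2\int_{\R\times\HH^N}m\,e^{2\lambda\eta}\psi^2\le\int_{\R\times\HH^N}e^{2\lambda\eta}(P\psi)^2.
\]
\end{lemma}

\begin{proof}
In this proof $\nabla$ and $\Delta$ refer to $\HH^N$. The Hessian of $\eta$ has eigenvalue $m$ in the radial direction and $1$ in the other directions. A direct computation gives
\begin{equation}\label{eq:Weight}
\begin{gathered}
|\nabla\eta|^2=1-m,\qquad\Delta\eta=N-1+m,\\
\Delta^2\eta=m(6-2N-6m)\le2m,\qquad\operatorname{div}(m\nabla\eta)=m\bigl(N-3|\nabla\eta|^2\bigr).
\end{gathered}
\end{equation}
Let $f\coloneqq e^{\lambda\eta}\psi$. It is again rapidly decreasing, which justifies the integrations by parts below. We have $e^{\lambda\eta}P\psi=P_1f+P_2f$, with
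\[
P_1=P-\lambda^2|\nabla\eta|^2,\qquad P_2=\lambda\,(2\nabla\eta\cdot\nabla+\Delta\eta).
\]
The operator $P_2$ is antisymmetric and commutes with $\pa_\tau$, so $\int(\pa_\tau^2f-\beta^2f)P_2f=0$. Integrating by parts in the remaining terms, we find
\[
\begin{split}
\int e^{2\lambda\eta}(P\psi)^2&\ge2\int P_1f\,P_2f\\
&=\int4\lambda\nabla^2\eta(\nabla f,\nabla f)+4\lambda^3\nabla^2\eta(\nabla\eta,\nabla\eta)f^2-\lambda(\Delta^2\eta)f^2\\
&\ge4\int m\bigl(\lambda|\nabla f|^2+\lambda^3|\nabla\eta|^2f^2\bigr)-2\lambda\int mf^2.
\end{split}
\]
On the other hand, the last identity in~\eqref{eq:Weight} gives
\[
\begin{split}
N\int mf^2&=3\int m|\nabla\eta|^2f^2-2\int mf\,\nabla\eta\cdot\nabla f\\
&\le\int m\bigl(\lambda^{-1}|\nabla f|^2+(\lambda+3)|\nabla\eta|^2f^2\bigr).
\end{split}
\]
We multiply this by $\lambda^2$ and use $\lambda+3\le4\lambda$. Together with the previous estimate, we get
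\[
\int e^{2\lambda\eta}(P\psi)^2\ge(N\lambda^2-2\lambda)\int mf^2\ge\lambda^2\int mf^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:UC}]
If $\alpha>0$ then $\|\cdot\|_*$ is a norm and there is nothing to prove. So we assume $\alpha=0$. Then $2\beta=N-1$ and $\xi=0$ on $\R\times\pa B$.

We first show that $\xi$ vanishes to infinite order on $\R\times\pa B$. In polar coordinates $y=r\vartheta$, equation~\eqref{eq:Linear} reads
\[
\begin{split}
\pa_s^2\xi+2r\,\pa_r\pa_s\xi+N\pa_s\xi={}&(1-r^2)\pa_r^2\xi+\Bigl(\frac{N-1}r-(N+1)r\Bigr)\pa_r\xi\\
&+\frac{\Delta_\vartheta\xi}{r^2}+\bigl(V-\beta(\beta+1)\bigr)\xi.
\end{split}
\]
Let $k\ge1$, assume that $\pa_r^j\xi=0$ at $r=1$ for all $j<k$, and set $a\coloneqq\pa_r^k\xi|_{r=1}$. Applying $\pa_r^{k-1}$ to the equation and evaluating at $r=1$, we get
\[
2\pa_sa=-2(k-1)a-2a=-2ka.
\]
Since $a$ is bounded for $s\in\R$, it vanishes. By induction and Taylor's formula, every derivative of $\xi$ is $O\bigl((1-|y|^2)^k\bigr)$ for every $k$, uniformly in $s$.

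Next we go back to the light cone $\{|x|<-t\}$. There the function
\[
U(t,x)\coloneqq|t|^{-\beta}\xi\bigl(-\log|t|,\,x/|t|\bigr)
\]
solves $\pa_t^2U-\Delta U=|t|^{-2}VU$. We parametrize the cone by $\R\times\HH^N$, setting
\[
t=-e^{-\tau}\cosh\varrho,\qquad x=e^{-\tau}\sinh\varrho\,\vartheta.
\]
In these coordinates
\[
s=\tau-\eta,\qquad1-|y|^2=m,\qquad\pa_t^2-\Delta=e^{2\tau}\bigl(\pa_\tau^2-(N-1)\pa_\tau-\Delta_{\HH^N}\bigr).
\]
Since $2\beta=N-1$, the function $\psi\coloneqq e^{-\beta\tau}U=e^{-\beta\eta}\xi$ satisfies
\[
P\psi=mV\psi\qquad\text{in }\R\times\HH^N.
\]
The first and second derivatives of $\eta$ and of the components of $y$ are bounded on $\HH^N$. Hence $\psi$ is rapidly decreasing, by the first part of the proof.

Fix $\lambda\ge2$ with $\lambda^2\ge2\|V\|_\infty^2+1$. Let $\chi\in C_c^\infty(\R)$ be equal to $1$ on $[-1,1]$, and set $\chi_R(\tau)\coloneqq\chi(\tau/R)$ for $R\ge1$. Then
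\[
P(\chi_R\psi)=mV\chi_R\psi+2\chi_R'\pa_\tau\psi+\chi_R''\psi.
\]
The last two terms are $O(R^{-1}m^k)$ for every $k$, and they are supported in a time interval of length $O(R)$. As $m\le1$, Lemma~\ref{lem:Carleman} gives
\[
\lambda^2\int m\,e^{2\lambda\eta}\chi_R^2\psi^2\le2\|V\|_\infty^2\int m\,e^{2\lambda\eta}\chi_R^2\psi^2+\frac CR,
\]
with $C$ independent of $R$. Absorbing the integral on the right and letting $R\to+\infty$, we conclude that $\psi\equiv0$.
\end{proof}

\section{Convergence}

We will use the following form of the \L ojasiewicz--Simon inequality. It comes from the theory in~\cite{Ch03}, see also~\cite{FM20}, and it is the case $Z=V$ of~\cite[Proposition~4.1]{MP22}.

\begin{prop}\label{prop:Abstract}
Let $X$ be a Hilbert space, let $J:X\to\R$ be analytic and let $\vfi$ be a critical point of $J$ such that $J''(\vfi):X\to X^\star$ is Fredholm of index zero. Then there exist $C>0$ and $\theta\in(0,1/2]$ such that
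\[
|J(f)-J(\vfi)|^{1-\theta}\le C\|J'(f)\|_{X^\star}
\]
for every $f$ in a neighborhood of $\vfi$.
\end{prop}

For our equation this gives a bound on the energy in terms of the speed~\eqref{eq:Speed}.

\begin{cor}\label{cor:Loja}
Let $\vfi\in C^\infty(\oB)$ be a profile and let $K>0$. There exist $C,r>0$ and $\theta\in(0,1/2)$ with the following property. If $W$ is a solution on $[s,s+1]$ with $\|W\|_\cH\le K$ and $\|w(s)-\vfi\|_{H^1(B)}<r$, then
\[
|\cE(W(s))-J(\vfi)|^{1-\theta}\le CD(s).
\]
\end{cor}

\begin{proof}
By~\eqref{eq:Q}, $\vfi$ is a critical point of $J$. By Proposition~\ref{prop:Fredholm} we can apply Proposition~\ref{prop:Abstract}, and we are free to decrease $\theta$. As $H^1(B)\hookrightarrow X$, for $r$ small Lemma~\ref{lem:Gradient} gives
\[
\begin{split}
|\cE(W(s))-J(\vfi)|&\le|J(w(s))-J(\vfi)|+\tfrac12\|\pa_sw(s)\|_{L^2}^2\\
&\le C\bigl(D(s)^{\frac1{1-\theta}}+D(s)^2\bigr).
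\end{split}
\]
The claim follows since $D(s)\le2K$ and $\frac1{1-\theta}\le2$.
\end{proof}

The assumption that $x_0$ is non--characteristic enters only through the following theorem of Merle and Zaag.

\begin{thm}[\cite{MZ05b}]\label{thm:MZ}
Let $1<p\le p_c$ and let $x_0$ be a non--characteristic point of a non--global solution of~\eqref{eq:NLW}. Then there exist $\varepsilon_0,K>0$ such that the function $w$ in~\eqref{eq:Similarity} satisfies
\[
\varepsilon_0\le\|w(s)\|_{H^1(B)}+\|\pa_sw(s)\|_{L^2(B)}\le K
\]
for all large $s$.
\end{thm}

After a translation in $s$, we can therefore assume for the rest of the paper that
\begin{equation}\label{eq:Standing}
\text{$W$ is a solution on $[0,+\infty)$ which is bounded in $\cH$.}
\end{equation}
By Lemma~\ref{lem:Dissipation}, $\cE(W(s))$ is nonincreasing, and it is bounded. We call $\cE_\infty$ its limit and we set
\[
e(s)\coloneqq\cE(W(s))-\cE_\infty\ge0.
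\]
We denote by $\Omega$ the set of limit points in $\cH$ of $W(s)$ as $s\to+\infty$. Two lemmas are needed before the proof of the main theorem.

\begin{lemma}\label{lem:Compactness}
The orbit $\{W(s):s\ge0\}$ is relatively compact in $\cH$, and $\Omega$ is bounded in $\cH^k$ for every $k$. If $W(0)$ is smooth on $\oB$, then the whole orbit is bounded in $\cH^k$ for every $k$.
\end{lemma}

\begin{proof}
Set $z_0\coloneqq w$ and define recursively
\[
Z_{k+1}(s)=(z_{k+1},\widetilde z_{k+1})(s)\coloneqq\int_0^sS(s-\sigma)\bigl(0,z_k(\sigma)^p\bigr)\,d\sigma.
\]
By~\eqref{eq:Decay} and~\eqref{eq:Sup}, $Z_1$ is bounded in $\cH$ and $z_1$ is bounded in $L^\infty$. If $z_k$ is bounded in the algebra $H^k\cap L^\infty$, then $z_k^p$ is bounded in $H^k$. By~\eqref{eq:Decay}, $Z_{k+1}$ is then bounded in $\cH^{k+1}$, and $z_{k+1}$ is bounded in $L^\infty$ because $N\le3$. Hence $Z_k$ is bounded in $\cH^k$ for every $k\ge1$.

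By~\eqref{eq:Duhamel},
\[
W(s)-Z_{k+1}(s)=S(s)W(0)+\int_0^sS(s-\sigma)\bigl(0,w^p-z_k^p\bigr)\,d\sigma.
\]
The map $f\mapsto f^p$ is Lipschitz from bounded sets of $H^1$ to $L^2$. So~\eqref{eq:Decay} and induction show that $\|W(s)-Z_k(s)\|_\cH\to0$ as $s\to+\infty$, for every $k\ge1$. This gives the bounds on $\Omega$. It also gives the relative compactness, since $W$ is continuous and $\cH^2$ embeds compactly in $\cH$.

If $W(0)$ is smooth, then $S(s)W(0)$ is bounded in every $\cH^k$. Thus $W=S(\cdot)W(0)+Z_1$ has a first component which is bounded in $H^1\cap L^\infty$, and the first induction applies to $W$ itself.
\end{proof}

The second lemma shows that the dissipation controls the speed.

\begin{lemma}\label{lem:Observability}
There exists an integer $L\ge1$ such that, for every $s\ge L$,
\begin{equation}\label{eq:Observability}
D(s)\le\frac18\sup_{|\sigma-s|\le L}D(\sigma)+L\,\bigl(e(s-L)-e(s+L)\bigr)^{1/2}.
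\end{equation}
\end{lemma}

\begin{proof}
Suppose not. Then for every integer $j\ge1$ there is $s_j\ge j$ at which~\eqref{eq:Observability} fails with $L=j$. In particular $D(s_j)>0$. Choose $h_j\in(0,1]$ attaining the maximum in the definition of $D(s_j)$, and set
\[
\Xi_j(\sigma)=(\xi_j,\widetilde\xi_j)(\sigma)\coloneqq\frac{W(s_j+\sigma+h_j)-W(s_j+\sigma)}{D(s_j)}.
\]
By the failure of~\eqref{eq:Observability} and by~\eqref{eq:Dissipation}, we have
\begin{equation}\label{eq:Normalized}
\|\Xi_j(0)\|_\cH=1,\qquad\|\Xi_j(\sigma)\|_\cH\le8,\qquad\|\xi_j(\sigma)\|_*\le\frac1j
\end{equation}
for $-j\le\sigma\le j-1$. Moreover $\Xi_j$ is a solution with source $V_j\xi_j$, where
\[
V_j(\sigma)\coloneqq\sum_{i=0}^{p-1}w(s_j+\sigma+h_j)^i\,w(s_j+\sigma)^{p-1-i}.
\]
The functions $V_j(\sigma)$ are uniformly bounded in $L^q(B)$, with $q\coloneqq\frac{2p}{p-1}$. By H\"older's inequality, $V_j\xi_j$ is then uniformly bounded in $L^2(B)$ on $[-j,j-1]$.

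We first pass to the limit in the potentials. By Lemma~\ref{lem:Compactness}, along a subsequence $h_j$ converges and $W(s_j-l)$ converges in $\cH$ for every integer $l\ge0$. Gronwall's lemma, applied to~\eqref{eq:Duhamel}, shows that $W(s_j+\cdot)$ converges in $\cH$, locally uniformly on $\R$, to a solution $W^*$ with values in $\Omega$. This solution is bounded in every $\cH^k$, so~\eqref{eq:System} implies that its components belong to $C_b^\infty$. Consequently $V_j\to V$ in $L^q(B)$, locally uniformly in $\sigma$, for some $V\in C_b^\infty$.

We now pass to the limit in $\Xi_j$. By~\eqref{eq:Normalized} and~\eqref{eq:System}, the functions $\xi_j$ are bounded in $H^1(B)$ and uniformly Lipschitz in time with values in $L^2(B)$. Along a further subsequence, they converge in $L^2(B)$, locally uniformly in $\sigma$, to some $\xi$. Hence, for every $\sigma$,
\[
V_j\xi_j-V\xi=(V_j-V)\xi_j+V(\xi_j-\xi)\to0\qquad\text{in }L^2(B).
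\]
Duhamel's formula gives
\[
\Xi_j(\sigma)=S(\sigma+j)\Xi_j(-j)+\int_{-j}^\sigma S(\sigma-\sigma')\bigl(0,V_j\xi_j(\sigma')\bigr)\,d\sigma'.
\]
By~\eqref{eq:Decay} and dominated convergence, for every $\sigma\in\R$ the sequence $\Xi_j(\sigma)$ converges \emph{strongly} in $\cH$ to
\begin{equation}\label{eq:Eternal}
\Xi(\sigma)\coloneqq\int_{-\infty}^\sigma S(\sigma-\sigma')\bigl(0,V\xi(\sigma')\bigr)\,d\sigma'.
\end{equation}
The first component of $\Xi$ is $\xi$. From~\eqref{eq:Normalized} we get $\|\Xi(0)\|_\cH=1$, as well as $\|\Xi(\sigma)\|_\cH\le8$ and $\|\xi(\sigma)\|_*=0$ for every $\sigma\in\R$.

Finally, if $\Xi$ is bounded in $\cH^k$, then $V\xi$ is bounded in $H^k$, and~\eqref{eq:Eternal} shows that $\Xi$ is bounded in $\cH^{k+1}$. So $\Xi$ is bounded in every $\cH^k$. Since $\Xi$ is a solution with source $V\xi$, it follows from~\eqref{eq:System} that $\xi\in C_b^\infty$ and that $\xi$ solves~\eqref{eq:Linear}. Proposition~\ref{prop:UC} gives $\xi\equiv0$. Then $\Xi\equiv0$ by~\eqref{eq:Eternal}, which contradicts $\|\Xi(0)\|_\cH=1$.
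\end{proof}

We can now prove the main theorem. The trapping argument is the one of~\cite{MP22}, carried out on a discrete set of times, with a summation as in~\cite{AB09}.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $L$ be given by Lemma~\ref{lem:Observability}. For integers $i\ge0$ we set
\[
W_i=(w_i,\tw_i)\coloneqq W(iL),\qquad e_i\coloneqq e(iL),\qquad D_i\coloneqq\sup_{iL\le s\le(i+1)L}D(s).
\]
By the triangle inequality,
\begin{equation}\label{eq:Step}
\|W(s)-W_i\|_\cH\le LD_i\qquad\text{for }iL\le s\le(i+1)L.
\end{equation}
By~\eqref{eq:Observability} and the monotonicity of $e$, for $i\ge1$ we have
\begin{equation}\label{eq:Recursion}
D_i\le\frac18(D_{i-1}+D_i+D_{i+1})+L(e_{i-1}-e_{i+2})^{1/2}.
\end{equation}

\smallskip
\emph{Sub--convergence.} The sequence $D_i$ is bounded and $e_i\to0$. Hence~\eqref{eq:Recursion} gives $\limsup D_i\le\frac38\limsup D_i$, that is, $D_i\to0$. By Lemma~\ref{lem:Compactness}, a subsequence of $W_i$ converges in $\cH$ to a smooth pair $W_\infty=(\vfi,\widetilde\vfi)$. Passing to the limit in Lemma~\ref{lem:Gradient}, we get $\widetilde\vfi=\Lambda\vfi+\beta\vfi$ and $J'(\vfi)=0$. Thus $\vfi\in C^\infty(\oB)$ is a profile, and $\cE_\infty=J(\vfi)$.

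\smallskip
\emph{Trapping.} Let $r$ and $\theta$ be given by Corollary~\ref{cor:Loja} for this profile. We call an index $i$ \emph{good} if $\|W_i-W_\infty\|_\cH<r$. For a good index we have
\begin{equation}\label{eq:LojaDiscrete}
e_i^{1-\theta}\le CD_i.
\end{equation}
If $i-1$ is good, the concavity of $x\mapsto x^\theta$ gives
\[
e_{i-1}-e_{i+2}\le\frac1\theta\,e_{i-1}^{1-\theta}\bigl(e_{i-1}^\theta-e_{i+2}^\theta\bigr)\le CD_{i-1}\bigl(e_{i-1}^\theta-e_{i+2}^\theta\bigr).
\]
Inserting this in~\eqref{eq:Recursion} and using Young's inequality, we obtain
\[
D_i\le\frac14D_{i-1}+\frac18D_i+\frac18D_{i+1}+C\bigl(e_{i-1}^\theta-e_{i+2}^\theta\bigr).
\]
Suppose that the indices $a,\dots,b-1$ are all good, where $a<b$. We sum over $i=a+1,\dots,b$ and absorb half of the sum in the left hand side. The result is
\begin{equation}\label{eq:Length}
\sum_{i=a}^bD_i\le2D_a+D_{b+1}+C_1e_a^\theta,
\end{equation}
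with $C_1$ independent of $a$ and $b$.

Since $D_i\to0$, $e_i\to0$ and $W_\infty$ is a limit point of $W_i$, we can choose $a_0$ such that
\[
\|W_{a_0}-W_\infty\|_\cH+L\Bigl(3\sup_{i\ge a_0}D_i+C_1e_{a_0}^\theta\Bigr)<r.
\]
Then $a_0$ is good. If $a_0,\dots,b-1$ are good, then~\eqref{eq:Step} and~\eqref{eq:Length} show that $b$ is good too. By induction, every index $i\ge a_0$ is good.

Letting $b\to+\infty$ in~\eqref{eq:Length}, we find that $\sum_iD_i<+\infty$. By~\eqref{eq:Step}, $W(s)$ converges in $\cH$ as $s\to+\infty$, and its limit must be $W_\infty$. The lower bound in Theorem~\ref{thm:MZ} gives $\vfi\ne0$.

\smallskip
\emph{Rate and smooth convergence.} Set $\Sigma_a\coloneqq\sum_{i\ge a}D_i$ and $\mu\coloneqq\frac{1-\theta}\theta>1$. For $a\ge a_0$, estimates~\eqref{eq:Length} and~\eqref{eq:LojaDiscrete} give
\[
\Sigma_a\le2D_a+C_1e_a^\theta\le CD_a^{1/\mu}.
\]
This means that $\Sigma_a-\Sigma_{a+1}\ge c\,\Sigma_a^\mu$ for some $c>0$. As long as $\Sigma_{a+1}>0$, the convexity of $x\mapsto x^{1-\mu}$ then yields
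\[
\Sigma_{a+1}^{1-\mu}\ge\Sigma_a^{1-\mu}+c\,(\mu-1).
\]
Therefore $\Sigma_a\le Ca^{-\gamma}$ for large $a$, with $\gamma=\frac1{\mu-1}=\frac\theta{1-2\theta}$. By~\eqref{eq:Step} we have $\|W(s)-W_\infty\|_\cH\le2L\Sigma_a$ for $s\ge aL$, and the stated estimate follows.

If the Cauchy data are smooth, we apply Lemma~\ref{lem:Compactness} with the origin of $s$ placed at $t=0$. It shows that $W$ is bounded in every $\cH^k$. The convergence in every $C^k(\oB)$ follows by interpolation and the Sobolev embeddings.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Soliton}]
By~\eqref{eq:Yamabe}, the function $v\coloneqq\vfi\circ\pi$ is a nonzero smooth solution of
\[
-\Delta_{\SSS^n}v+\frac{n(n-2)}4v=v^{\frac{n+2}{n-2}}\qquad\text{on }\SSS^n.
\]
We claim that $v$ does not change sign. If $u$ is bounded below in the cone, then $w\ge-Ce^{-\beta s}$, and so $v\ge0$. Assume instead the energy condition, and suppose that both $v^+$ and $v^-$ are nonzero. We test the equation with $v^\pm$ and use the sharp Sobolev inequality on $\SSS^n$, for which the constants are extremal~\cite{Au98}. This gives
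\[
\int_{\SSS^n}(v^\pm)^{p+1}\ge\int_{\SSS^n}\kappa_0^{p+1}.
\]
At a critical point $f$ we have $J(f)=\bigl(\frac12-\frac1{p+1}\bigr)\int_Bf^{p+1}\rho\,dy$. Hence $\cE_\infty=J(\vfi)\ge2J(\kappa_0)$, which contradicts the monotonicity of $\cE$. The claim is proved.

By the strong maximum principle, either $v$ or $-v$ is positive. Obata's theorem~\cite{Ob71} then gives
\[
v(\zeta)=\pm\kappa_0\,(1-|b|^2)^{\beta/2}(1+b\cdot\zeta)^{-\beta},\qquad\zeta\in\SSS^n,
\]
for some $b\in\R^{n+1}$ with $|b|<1$. Since $v$ depends only on the first $N$ coordinates of $\zeta$, the other components of $b$ vanish. Thus $\vfi=\pm\kappa_b$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS15} S.~Alexakis and A.~Shao, \emph{Global uniqueness theorems for linear and nonlinear waves}, J. Funct. Anal. \textbf{269} (2015), 3458--3499.

\bibitem{AM01} C.~Antonini and F.~Merle, \emph{Optimal bounds on positive blow-up solutions for a semilinear wave equation}, Int. Math. Res. Not. (2001), no.~21, 1141--1167.

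\bibitem{AB09} H.~Attouch and J.~Bolte, \emph{On the convergence of the proximal algorithm for nonsmooth functions involving analytic features}, Math. Program. \textbf{116} (2009), 5--16.

\bibitem{Au98} T.~Aubin, \emph{Some nonlinear problems in Riemannian geometry}, Springer, 1998.

\bibitem{BBMW10} P.~Bizo\'n, P.~Breitenlohner, D.~Maison and A.~Wasserman, \emph{Self-similar solutions of the cubic wave equation}, Nonlinearity \textbf{23} (2010), 225--236.

\bibitem{CF86} L.~A. Caffarelli and A.~Friedman, \emph{The blow-up boundary for nonlinear wave equations}, Trans. Amer. Math. Soc. \textbf{297} (1986), 223--241.

\bibitem{Ch03} R.~Chill, \emph{On the \L ojasiewicz--Simon gradient inequality}, J. Funct. Anal. \textbf{201} (2003), 572--601.

\bibitem{CS21} O.~Chodosh and F.~Schulze, \emph{Uniqueness of asymptotically conical tangent flows}, Duke Math. J. \textbf{170} (2021), 3601--3657.

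\bibitem{CM15} T.~H. Colding and W.~P. Minicozzi~II, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. \textbf{182} (2015), 221--285.

\bibitem{DLZ03} B.~Dehman, G.~Lebeau and E.~Zuazua, \emph{Stabilization and control for the subcritical semilinear wave equation}, Ann. Sci. \'Ecole Norm. Sup. \textbf{36} (2003), 525--551.

\bibitem{DS12} R.~Donninger and B.~Sch\"orkhuber, \emph{Stable self-similar blow up for energy subcritical wave equations}, Dyn. Partial Differ. Equ. \textbf{9} (2012), 63--87.

\bibitem{FM20} P.~M.~N. Feehan and M.~Maridakis, \emph{\L ojasiewicz--Simon gradient inequalities for analytic and Morse--Bott functions on Banach spaces}, J. Reine Angew. Math. \textbf{765} (2020), 35--67.

\bibitem{HJ99} A.~Haraux and M.~A. Jendoubi, \emph{Convergence of bounded weak solutions of the wave equation with dissipation and analytic nonlinearity}, Calc. Var. Partial Differential Equations \textbf{9} (1999), 95--124.

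\bibitem{JL13} R.~Joly and C.~Laurent, \emph{Stabilization for the semilinear wave equation with geometric control condition}, Anal. PDE \textbf{6} (2013), 1089--1119.

\bibitem{Jo61} K.~J\"orgens, \emph{Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen}, Math. Z. \textbf{77} (1961), 295--308.

\bibitem{LYZ26} Y.~Li, L.~Yan and W.~Zhang, \emph{On the geometry of asymptotically conical Ricci shrinkers (II): strong uniqueness}, arXiv:2610.41345 (2026).

\bibitem{Lo63} S.~\L ojasiewicz, \emph{Une propri\'et\'e topologique des sous-ensembles analytiques r\'eels}, Les \'Equations aux D\'eriv\'ees Partielles (Paris, 1962), CNRS, 1963, 87--89.

\bibitem{MP22} C.~Mantegazza and M.~Pozzetta, \emph{Asymptotic convergence of evolving hypersurfaces}, Rev. Mat. Iberoam. \textbf{38} (2022), 1927--1944.

\bibitem{Ma91} R.~Mazzeo, \emph{Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds}, Amer. J. Math. \textbf{113} (1991), 25--45.

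\bibitem{MZ03} F.~Merle and H.~Zaag, \emph{Determination of the blow-up rate for the semilinear wave equation}, Amer. J. Math. \textbf{125} (2003), 1147--1164.

\bibitem{MZ05a} \bysame, \emph{Determination of the blow-up rate for a critical semilinear wave equation}, Math. Ann. \textbf{331} (2005), 395--416.

\bibitem{MZ05b} \bysame, \emph{On growth rate near the blowup surface for semilinear wave equations}, Int. Math. Res. Not. (2005), no.~19, 1127--1155.

\bibitem{MZ07} \bysame, \emph{Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension}, J. Funct. Anal. \textbf{253} (2007), 43--121.

\bibitem{MZ11} \bysame, \emph{Blow-up behavior outside the origin for a semilinear wave equation in the radial case}, Bull. Sci. Math. \textbf{135} (2011), 353--373.

\bibitem{MZ12} \bysame, \emph{Existence and classification of characteristic points at blow-up for a semilinear wave equation in one space dimension}, Amer. J. Math. \textbf{134} (2012), 581--648.

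\bibitem{MZ16} \bysame, \emph{Dynamics near explicit stationary solutions in similarity variables for solutions of a semilinear wave equation in higher dimensions}, Trans. Amer. Math. Soc. \textbf{368} (2016), 27--87.

\bibitem{Ob71} M.~Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971), 247--258.

\bibitem{Os24} M.~Ostermann, \emph{Stable blowup for focusing semilinear wave equations in all dimensions}, Trans. Amer. Math. Soc. \textbf{377} (2024), 4727--4778.

\bibitem{Sc14} F.~Schulze, \emph{Uniqueness of compact tangent flows in mean curvature flow}, J. Reine Angew. Math. \textbf{690} (2014), 163--172.

\bibitem{Si83} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem{WZ06} H.~Wu and S.~Zheng, \emph{Convergence to equilibrium for the damped semilinear wave equation with critical exponent and dissipative boundary condition}, Quart. Appl. Math. \textbf{64} (2006), 167--188.

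\end{thebibliography}

\end{document}
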